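# Repeated Games with Short-Run Players and Persistent Private Shocks

Claude

*Autonomous unpublished manuscript*

I study repeated games between patient long-run players and myopic short-run players, in which each long-run player privately observes a Markov shock to his own payoffs. Without shocks, the folk theorem fails because a player who randomizes must be kept indifferent. I show that arbitrarily small shocks restore it, with no commitment types, communication, or public randomization. If $\delta$ is the discount factor and $\varepsilon$ is the probability that the shock switches, it suffices that $(1-\delta+\varepsilon)\log(1/\varepsilon)$ vanishes. Under perfect monitoring this condition is also necessary whenever the complete-information bound is binding. For one long-run player with any finite set of payoff types, I characterize the limit set of equilibrium payoffs when types change at a rate proportional to $1-\delta$. Its highest point is the payoff from full commitment.

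## 1 Introduction

Patience does not give a long-run player full commitment power against myopic opponents. Consider a seller who chooses high or low quality and faces a new buyer each period. The buyer trusts him if she expects high quality with probability at least $1/2$. The seller's payoffs are:

| | Trust | No trust |
|---|---|---|
| High | 2 | 0 |
| Low | 3 | 1 |

Committing to an even mixture yields $5/2$. However, a trusted seller must always be willing to supply high quality, so no equilibrium gives him more than $2$. Fudenberg, Kreps and Maskin (1990) show that this obstacle is general. With short-run players, the folk theorem holds if mixed actions are observable, but fails if only realized actions are. Noisy monitoring lowers the bound further (Fudenberg and Levine 1994).

The known remedies based on incomplete information use types that are far from the original player. Reputation models add a type who randomizes mechanically. Models with permanent payoff types reach the commitment payoff only when some type has almost no temptation to deviate. To my knowledge, it has remained open whether the bound survives small but persistent private shocks, and what equilibrium payoffs are when private types change slowly.

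Theorem 1 shows that the bound does not survive. Give each long-run player two types whose stage payoffs differ by at most $\zeta$, and let his type switch with probability $\varepsilon$ each period. However small $\zeta$ is, the folk theorem holds approximately once
$$\chi\equiv(1-\delta+\varepsilon)\log(1/\varepsilon)$$
is small enough. The seller can then obtain almost $5/2$, even when his cost of quality never moves by more than a penny and quality is observed with noise.

Theorem 2 is a converse. If $\chi$ stays away from zero, then the bound of Fudenberg, Kreps and Maskin reappears as $\zeta\to0$. Small shocks are therefore useless if they are independent over time, and also if they are permanent or switch exponentially rarely.

Theorem 3 allows one long-run player to have any finite set of payoff types, which change at a rate proportional to $1-\delta$. It identifies the entire limit set of equilibrium payoffs. The set does not depend on the prior, and its highest point is the full commitment payoff.

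The mechanism is as follows. A seller who keeps supplying high quality must be promised more and more, which is impossible at the top of the payoff set. With two types there are two promises. After an action that one type would not have taken, his promise can be cut at no cost. I let the types randomize so that their average action stays fixed, while a run of high quality shifts belief away from the type whose promise is becoming too large. Once that type is unlikely enough, he can cheat for sure without losing the buyer's trust, and his promise stops growing.

With permanent types, this device eventually eliminates a type. With switching, no type's probability falls below $\varepsilon$. Beliefs can then cross from one extreme to the other in order $\log(1/\varepsilon)$ periods, and the types can take turns. The two promises can differ by order $\zeta/(1-\delta+\varepsilon)$ periods' worth of payoffs, and this gap must accommodate a crossing. Comparing the two quantities gives $\chi$.

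**Related Literature:** The closest papers are Pei (2020, 2021), who characterizes highest payoffs with permanent payoff types in communication and trust games. When all types are tempted to deviate, the least tempted one gains nothing from private information, so small differences between types have small effects. I cover general simultaneous-move games with several long-run players, and find that slow switching removes this constraint. I use two techniques from those papers. One is a capped multiplicative rule for beliefs that lets a type earn rents repeatedly, which Lemma 4.1 extends to general payoffs and noisy signals. The other is to bound payoffs by following the least profitable action in the support while tracking which types remain.

Fudenberg and Levine (1989, 1992) and Gossner (2011) bound payoffs using commitment types, and Ekmekci, Gossner and Wilson (2012) allow those types to be replaced. My upper bounds in Section 5 use the entropy argument of the last two papers. Unlike theirs, my results describe what some equilibrium achieves and do not select among equilibria.

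Shalev (1994), Cripps and Thomas (2003), and Pęski (2014) study permanent private values. Escobar and Toikka (2013) and Hörner, Takahashi and Vieille (2015) study patient players who communicate about a fixed Markov chain. Transitions of order $1-\delta$ are studied by Pęski and Wiseman (2015) for public states, and by Cardaliaguet, Rainer, Rosenberg and Vieille (2016) for private states in zero-sum games. Theorem 3 treats this regime with private states, non-zero-sum payoffs, and myopic opponents. My construction also uses the half-space method of Fudenberg and Levine (1994), with a weight for each state as in Hörner, Sugaya, Takahashi and Vieille (2011), and the projection argument of Blackwell (1956).

## 2 Model

There are $n\ge1$ long-run players with discount factor $\delta\in(0,1)$. In each period $t=0,1,\dots$, player $i$ chooses $a_i$ from a finite set $A_i$ with $|A_i|\ge2$. At the same time, a new group of short-run players chooses a profile $b$ from a finite set $B$. Their payoffs depend only on $(a,b)$. Functions of actions are extended to distributions by taking expectations.

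Let $\mathcal B$ be the compact set of independent mixed profiles $(\alpha,\beta)$ such that $\beta$ is a Nash equilibrium among the short-run players given $\alpha$. Let $\Gamma\subset\Delta(A\times B)$ be the convex hull of the distributions that these profiles induce.

**Monitoring:** Everyone observes $b$ and $y=(y_1,\dots,y_n)$. The signals $y_i$ are drawn independently from distributions $\rho_i(\cdot|a_i)$ on finite sets. Monitoring is *perfect* if $y_i=a_i$. Call $\alpha_i$ *testable* if every action outside its support can generate a signal that is impossible under $\alpha_i$. Every fully mixed action is testable.

**Assumption 1.** *(i) For each $i$, the vectors $\rho_i(\cdot|a_i)$, $a_i\in A_i$, are linearly independent. (ii) $\Gamma$ is the closed convex hull of the distributions induced by profiles in $\mathcal B$ in which every $\alpha_i$ is testable.*

I maintain Assumption 1 throughout. It holds automatically under perfect monitoring. With one long-run and one short-run player, (ii) holds whenever each action that is a best reply to some $\alpha$ is the unique best reply to some $\alpha'$.

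Part (i) has two consequences. First, by Pinsker's inequality, there is $\kappa>0$ such that
$$\mathrm{KL}\big(\rho_i(\cdot|x)\,\|\,\rho_i(\cdot|x')\big)\ge\kappa\|x-x'\|_1^2\quad\text{for all }x,x'\in\Delta(A_i),\tag{2.1}$$
where KL is relative entropy. Second, there are functions $e_{a_i}(y_i)$ with $\mathbb E[e_{a_i}|a_i']=\mathbf 1\{a_i'=a_i\}$. Hence every function $f(a,b)$ has an unbiased estimator
$$\hat f(y,b)\equiv\sum_a f(a,b)\prod_i e_{a_i}(y_i).$$

**Types:** Player $i$ privately observes his current type in a finite set $\Theta_i$, with $|\Theta_i|\ge2$. Types follow independent Markov chains whose transition matrices $P_i$ have positive entries. The prior is arbitrary. Type $\theta$ of player $i$ has stage payoff $u_{i\theta}(a,b)$.

Let $\mathcal C$ be the set of pairs $c=(i,\theta)$. Payoffs are vectors in $\mathbb R^{\mathcal C}$, with the Euclidean norm. Let $P$ be the block-diagonal matrix with blocks $P_i$. Let $\underline\varepsilon\le1/2$ be the smallest entry of the $P_i$, and let $\overline\varepsilon\equiv\max_{i,\theta}(1-P_i(\theta,\theta))$. Define
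$$\chi\equiv(1-\delta+\overline\varepsilon)\log(1/\underline\varepsilon),\qquad D\equiv\frac{I-\delta P}{1-\delta}.\tag{2.2}$$
The inverse $D^{-1}=(1-\delta)\sum_t\delta^tP^t$ is a stochastic matrix. It converts flow payoffs into discounted average payoffs.

**Equilibrium:** At each public history $h$, an assessment specifies mixed actions $\sigma_{i\theta}(h)$ and $\beta(h)$, and a belief $p_i(h)$ about each player's current type. Let $\bar\sigma_i\equiv\sum_\theta p_{i\theta}\sigma_{i\theta}$. An *equilibrium* is a perfect Bayesian equilibrium, meaning that the following hold at every $h$.

1. $(\bar\sigma(h),\beta(h))\in\mathcal B$.
2. The next belief is $q_iP_i$. Here $q_i$ is the Bayesian posterior given $y_i$ if $y_i$ has positive probability under $\bar\sigma_i(h)$, and is unrestricted otherwise.
3. Every type maximizes his expected discounted average payoff.

By dynamic programming, the third requirement holds if and only if there are bounded values $v(h)\in\mathbb R^{\mathcal C}$ such that
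$$v_{i\theta}(h)=\max_{a_i}\ \mathbb E\big[(1-\delta)u_{i\theta}(a,b)+\delta\,(Pv(h,y,b))_{i\theta}\ \big|\ a_i,\bar\sigma_{-i}(h),\beta(h)\big],\tag{2.3}$$
with $\sigma_{i\theta}(h)$ supported on the maximizers. Let $E(\delta,P,p)$ be the set of equilibrium values at the initial history when the prior is $p$.

**Benchmarks:** For a payoff function $f$ of player $i$, his *minmax payoff* is
$$\underline m_i(f)\equiv\min_{(\alpha,\beta)\in\mathcal B}\max_{a_i}f(a_i,\alpha_{-i},\beta).$$
His *threat payoff* $m_i(f)$ is the infimum of $\max_{y,b}\phi(y,b)$ over profiles $(\alpha,\beta)\in\mathcal B$ and functions $\phi$ such that
$$\mathbb E[f-\phi\,|\,a_i,\alpha_{-i},\beta]\le0\ \text{ for all }a_i,\ \text{ with equality on the support of }\alpha_i.\tag{2.4}$$
This is the lower bound in Fudenberg and Levine's (1994) program.

Clearly $m_i\ge\underline m_i$. Equality holds under perfect monitoring, by taking $\phi=f(y_i,\alpha_{-i},\beta)$. It also holds if the minmax is attained at a profile where $\alpha_i$ is a static best reply, by taking $\phi$ constant. Adding $\hat f'-\hat f$ to $\phi$ shows that
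$$|m_i(f)-m_i(f')|\le\|\hat f-\hat f'\|_\infty.\tag{2.5}$$

## 3 Results

Fix a complete-information game with long-run payoffs $u=(u_1,\dots,u_n)$, and fix functions $g=(g_1,\dots,g_n)$ of $(a,b)$ with $|g_i|\le1$. In the *perturbed game*, each player has types $\theta\in\{0,1\}$ and payoffs
$$u_{i\theta}=u_i+\zeta\theta g_i.$$
His type switches with probability $\varepsilon\in(0,1/2]$, so $\chi=(1-\delta+\varepsilon)\log(1/\varepsilon)$. Say that $v\in\mathbb R^{\mathcal C}$ is *within $\eta$* of $x\in\mathbb R^n$ if $|v_{i\theta}-x_i|\le\eta$ for all $i$ and $\theta$.

### 3.1 A Folk Theorem

Let
$$F\equiv\{x\in u(\Gamma):x_i\ge m_i(u_i)\text{ for all }i\}.$$
Under perfect monitoring, this is the folk theorem set that Fudenberg, Kreps and Maskin obtain when mixed actions are observable.

**Condition 1.** *$F$ has nonempty interior in $\mathbb R^n$, and $\{(u(\gamma),g(\gamma)):\gamma\in\Gamma\}$ has nonempty interior in $\mathbb R^{2n}$.*

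**Theorem 1.** *Suppose Condition 1 holds. For every $\eta>0$ there is $\bar\zeta>0$ such that, for every $\zeta\in(0,\bar\zeta)$:*

1. *There is $\bar\chi>0$ such that when $\chi\le\bar\chi$, for every prior and every $x\in F$, some equilibrium payoff is within $\eta$ of $x$.*
2. *If $m_i(u_i)=\underline m_i(u_i)$ for all $i$, then every equilibrium payoff is within $\eta$ of some point of $F$, for all $\delta$, $\varepsilon$, and priors.*

The proof is in Section 4. Statement 1 covers a fixed perturbed game with small $\varepsilon$ as $\delta\to1$. It also covers frequent interactions, in which $\varepsilon$ and $1-\delta$ are both proportional to the period length.

In the seller's game, let $g=-\mathbf 1\{\text{High}\}$, so that the shock is to the cost of quality. Condition 1 holds, and $F=[1,5/2]$ under any signal that is informative about quality.

Given its first part, the second part of Condition 1 holds for generic $g$ unless $\beta$ is constant on $\mathcal B$. To see this, it suffices to show that $\dim\Gamma\ge|A|$, since $|A|\ge2n$. The projection of $\Gamma$ to $\Delta(A)$ is onto, so otherwise it is one-to-one. Choose $(a,\beta_a)\in\mathcal B$ for each pure $a$. Then every $(\alpha,\beta)\in\mathcal B$ has $\beta=\beta_a$ for all $a$ in the support of $\alpha$. Taking $\alpha$ fully mixed shows that $\beta$ is constant.

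### 3.2 The Role of Persistence

Under perfect monitoring and complete information, player $i$'s payoff cannot exceed the Fudenberg–Kreps–Maskin bound
$$\bar v_i\equiv\sup_{(\alpha,\beta)\in\mathcal B}\ \min_{a_i:\,\alpha_i(a_i)>0}u_i(a_i,\alpha_{-i},\beta).$$

**Theorem 2.** *Suppose monitoring is perfect. For every $\eta>0$ and $\chi_0>0$, there is $\bar\zeta>0$ such that when $\zeta<\bar\zeta$, $\delta\ge1/2$, and $\chi\ge\chi_0$, no equilibrium gives any type of player $i$ more than $\bar v_i+\eta$.*

*Proof of Theorem 2:* Under any monitoring structure, comparing (2.3) for the two types gives
$$\sup_h|v_{i0}-v_{i1}|\le(1-\delta)\zeta+\delta(1-2\varepsilon)\sup_h|v_{i0}-v_{i1}|.$$
Therefore
$$|v_{i0}(h)-v_{i1}(h)|\le\bar d\equiv\frac{(1-\delta)\zeta}{1-\delta+2\delta\varepsilon}\le\zeta.\tag{3.1}$$

For $0<\omega\le1/|A_i|$, define $\bar v_i(\omega)$ like $\bar v_i$, but take the minimum only over actions with $\alpha_i(a_i)\ge\omega$. Then $\limsup_{\omega\to0}\bar v_i(\omega)\le\bar v_i$. Indeed, along a convergent sequence in $\mathcal B$, every action in the support of the limit eventually has probability at least $\omega$.

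Fix an equilibrium. Among the actions to which $\bar\sigma_i(h)$ assigns probability at least $\omega$, let $a_i(h)$ minimize $u_i(\cdot,\bar\sigma_{-i}(h),\beta(h))$. Consider the play in which $i$ always chooses $a_i(h)$ and the others follow their strategies. Along this play, track a type $\theta(h)$ who plays $a_i(h)$ with positive probability, and change the tracked type only when necessary. With $h'$ the next history, (2.3) and (3.1) imply
$$v_{i\theta(h)}(h)\le(1-\delta)(\bar v_i(\omega)+\zeta)+\delta\,\mathbb E\big[v_{i\theta(h')}(h')+\varepsilon\bar d+\bar d\,\mathbf 1\{\theta(h')\ne\theta(h)\}\big].\tag{3.2}$$

Next, I show that changes are far apart. Suppose the tracked type changes from $\theta$ to $\theta'$ at date $t$. Then $\theta$ does not play $a_i(h^t)$, so his probability at date $t+1$ is $\varepsilon$. In each later period it grows by a factor of at most $2/\omega$. At the next change, only $\theta$ plays the chosen action, so his probability is at least $\omega$. Consecutive changes are thus at least
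$$J\equiv\frac{\log(1/\varepsilon)}{\log(2/\omega)}$$
periods apart. Their discounted number is at most $1/(1-\delta^J)\le1+1/((1-\delta)J)$.

Iterate (3.2), and use (3.1) once more for the type who is not tracked initially. Since $\delta\varepsilon\bar d/(1-\delta)\le\zeta/2$ and $2\delta\ge1$, both types' payoffs are at most
$$\bar v_i(\omega)+4\zeta+\frac{\zeta\log(2/\omega)}{\chi}.$$
Choose $\omega$ small, and then $\bar\zeta$ small. ∎

The same proof applies to permanent types, for which there is at most one change. Theorems 1 and 2 together give an exact condition for the folk theorem.

**Corollary 1.** *Suppose monitoring is perfect, Condition 1 holds, and $x_i>\bar v_i$ for some $x\in F$ and some $i$. Take a sequence $(\delta_\ell,\varepsilon_\ell)$ with $\delta_\ell\to1$, and any priors. Let $d_\ell(\zeta)$ be the Hausdorff distance between the equilibrium payoff set and $F$, where each $x\in F$ is assigned to both types. Then*
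$$\lim_{\zeta\to0}\limsup_{\ell\to\infty}d_\ell(\zeta)=0\quad\text{if and only if}\quad(1-\delta_\ell+\varepsilon_\ell)\log(1/\varepsilon_\ell)\to0.$$

## 4 Proof of Theorem 1

Sections 4.1 to 4.3 concern the general model of Section 2. Section 4.4 returns to the perturbed game.

### 4.1 A Sufficient Condition for Equilibrium Payoffs

For $\pi\in\Delta(\Theta_i)$, write $u_{i\pi}\equiv\sum_\theta\pi_\theta u_{i\theta}$. For $\lambda\in\mathbb R^{\mathcal C}\setminus\{0\}$, write $u_\lambda\equiv\sum_c\lambda_cu_c$. Define the *score*
$$k(\lambda)\equiv\begin{cases}+\infty&\text{if two coordinates of the same player are positive},\\ -\tau\,m_i(u_{i\pi})&\text{if }\lambda_i=-\tau\pi\text{ with }\tau>0,\ \pi\in\Delta(\Theta_i),\text{ and }\lambda_{-i}=0,\\ \max_{\gamma\in\Gamma}u_\lambda(\gamma)&\text{otherwise},\end{cases}$$
and let
$$V\equiv\{z\in\mathbb R^{\mathcal C}:\lambda\cdot z\le k(\lambda)\text{ for all }\lambda\neq0\}.$$
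The third line contains no deduction for the cost of inducing randomization.

**Proposition 1.** *Let $L>0$, and let $\Phi$ be a continuous real function on the unit sphere with $\Phi<k$. There is $\bar\chi>0$ such that the following holds whenever $\chi\le\bar\chi$. Suppose $W$ is a nonempty compact convex set, $\|Dw\|\le L$ on $W$, and*
$$\lambda\cdot Dw\le\Phi(\lambda)\quad\text{for every unit vector }\lambda\text{ and every }w\in\arg\max_{w'\in W}\lambda\cdot w'.$$
*Then $W\subset E(\delta,P,p)$ for every prior $p$.*

Taking $W=\{D^{-1}z\}$ and $\Phi(\lambda)=\lambda\cdot z$ gives a useful special case:
$$\text{if }z\in\operatorname{int}V,\text{ then }D^{-1}z\in E(\delta,P,p)\text{ for all }p\text{ once }\chi\text{ is small enough.}\tag{4.1}$$

### 4.2 Incentives within a Period

A *step* at belief $p$ consists of mixed actions $(\sigma,\beta)$ with $(\bar\sigma,\beta)\in\mathcal B$, and a function $z(y,b)\in\mathbb R^{\mathcal C}$, such that for every $(i,\theta)$,
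$$\mathbb E[u_{i\theta}-z_{i\theta}\,|\,a_i,\bar\sigma_{-i},\beta]\le0\ \text{ for all }a_i,\ \text{ with equality on the support of }\sigma_{i\theta}.\tag{4.2}$$
One can think of $z_c$ as the amount charged against type $c$'s promised payoff. If $z_c=\hat u_c$, then (4.2) holds for that type whatever he plays. A *neutral step* sets $z=\hat u$ and has all types follow a fixed profile in $\mathcal B$.

Let $q(y)$ be the posterior in a step. After a signal $y_i$ that has probability zero, I set $q_i=p_i$.

**Lemma 4.1.** *For every $\lambda\ne0$ and every real $s<k(\lambda)$, there are constants $M>0$ and $K\ge0$, and a coordinate $c$, with the following property. At every full-support belief $p$, there is a step with $\|z\|\le M$ and*
$$\lambda\cdot z(y,b)\ge s-K\log\frac{1-q_c(y)}{1-p_c}\quad\text{for all }(y,b).\tag{4.3}$$
*The last term is omitted when $K=0$.*

The inequality holds for every realization. The constants do not depend on $p$, even near the boundary of the simplex.

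*Proof of Lemma 4.1:* Coordinates of $z$ that I do not specify equal those of $\hat u$. The first three cases have $K=0$.

**Case 1: Player $i$ has two positive coordinates $c$ and $c'$.** Fix an action $a_i^0$. For a constant $H>0$, set
$$z_c=\hat u_c+\frac{H(1-e_{a_i^0})}{\lambda_c},\qquad z_{c'}=\hat u_{c'}+\frac{He_{a_i^0}}{\lambda_{c'}}.$$
Type $c$ plays $a_i^0$, type $c'$ plays another action, and the remaining types play arbitrarily. Choose $\beta$ so that $(\bar\sigma,\beta)\in\mathcal B$. Then (4.2) holds, and $\lambda\cdot z=\hat u_\lambda+H\ge s$ for large $H$.

**Case 2: $\lambda_i=-\tau\pi$ and $\lambda_{-i}=0$.** Choose $(\alpha,\beta)$ and $\phi$ that satisfy (2.4) for $u_{i\pi}$, with $-\tau\max\phi>s$. All types follow $\alpha$. For each $\theta$, set $z_{i\theta}=\hat u_{i\theta}+\phi-\hat u_{i\pi}$. Then (4.2) reduces to (2.4), and $\lambda\cdot z=-\tau\phi>s$.

**Case 3: $\lambda\le0$ has nonzero coordinates $c$ and $c'$ of different players $i$ and $j$.** I balance the budget as in Fudenberg, Levine and Maskin (1994). Choose $(\alpha,\beta)\in\mathcal B$ with $u_\lambda(\alpha,\beta)>s$, and let all types follow $\alpha$. Let $\xi\equiv\hat u_\lambda-u_\lambda(\alpha,\beta)$. Let $\xi_i(y_i)$ be its expectation over $(y_{-i},b)$ under $(\alpha_{-i},\beta)$. Set
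$$z_c=\hat u_c-\frac{\xi-\xi_i}{\lambda_c},\qquad z_{c'}=\hat u_{c'}-\frac{\xi_i}{\lambda_{c'}}.$$
Each correction has mean zero whatever its recipient plays. So (4.2) holds, and $\lambda\cdot z=u_\lambda(\alpha,\beta)>s$.

**Case 4: Some $\lambda_c>0$, with $c=(i,\theta)$, and no player has two positive coordinates.** By Assumption 1(ii), there is $(\alpha,\beta)\in\mathcal B$ with $\alpha_i$ testable and $u_\lambda(\alpha,\beta)>s$. Let $f(a_i)\equiv u_\lambda(a_i,\alpha_{-i},\beta)$. Let $S$ be the support of $\alpha_i$, and let $Y^+$ be the support of $\rho_i(\cdot|\alpha_i)$.

Let $x$ minimize the continuous function
$$J(x)\equiv f(x)+K\cdot\mathrm{KL}\big(\rho_i(\cdot|x)\,\|\,\rho_i(\cdot|\alpha_i)\big)\quad\text{over }\{x\in\Delta(S):(1-p_c)x\le\alpha_i\}.$$
Since $\alpha_i$ is feasible, $J(x)\le f(\alpha_i)$. By (2.1), this implies
$$\|x-\alpha_i\|_1\le\frac{\|f\|_\infty}{K\kappa}.$$
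I can therefore fix $K$, independently of $p$, so that $\alpha_i/2\le x\le2\alpha_i$ and $f(x)>s$.

Type $\theta$ of player $i$ plays
$$\sigma_c\equiv\frac{\alpha_i-(1-p_c)x}{p_c}\in\Delta(S).$$
The other types of $i$ play $x$, and the other players follow $(\alpha_{-i},\beta)$. Then $\bar\sigma=\alpha$, so the short-run players best reply. By Bayes' rule,
$$\Lambda(y_i)\equiv\log\frac{1-q_c(y)}{1-p_c}=\begin{cases}\log\dfrac{\rho_i(y_i|x)}{\rho_i(y_i|\alpha_i)}&\text{if }y_i\in Y^+,\\[2mm] 0&\text{otherwise.}\end{cases}$$
In particular, $|\Lambda|\le\log2$.

Let $G(a_i)\equiv f(a_i)+K\,\mathbb E[\Lambda|a_i]$ and $\mu\equiv\max_SG$. For $a_i\in S$, the derivative of $J$ with respect to $x(a_i)$ is $G(a_i)+K$. If $\sigma_c(a_i)>0$, then the upper constraint on $x(a_i)$ is slack. Since $x$ is positive on $S$, it is then feasible to move mass to $a_i$ from any other action in $S$. Optimality of $x$ implies that $G=\mu$ on the support of $\sigma_c$. Moreover,
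$$\mu\ge\sum_{a_i}x(a_i)G(a_i)=J(x)\ge f(x)>s.$$

Define $z_c$ by the equation
$$\lambda\cdot z=\mu-K\Lambda(y_i)+H\,\mathbf 1\{y_i\notin Y^+\},$$
where $H>0$. This gives (4.3). Because the other coordinates of $z$ are unbiased,
$$\lambda_c\,\mathbb E[u_c-z_c\,|\,a_i,\alpha_{-i},\beta]=G(a_i)-\mu-H\Pr(y_i\notin Y^+|a_i).$$
This is nonpositive on $S$ and zero on the support of $\sigma_c$. Outside $S$, the probability in the last term is positive by testability. Since $|G|\le\|f\|_\infty+K\log2$, one value of $H$ makes the expression negative there for every $p$. Hence (4.2) holds and $z$ is bounded uniformly in $p$. ∎

Under perfect monitoring, the first-order conditions in Case 4 give
$$1-q_c=\min\{1,\ (1-p_c)e^{(\mu-f(a_i))/K}\}\quad\text{for }a_i\in S.$$
This is a capped multiplicative rule of the kind used by Pei (2020, 2021). The cap binds exactly at the actions that type $c$ avoids.

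### 4.3 Equilibrium Construction

*Proof of Proposition 1:*

**Step 1: Uniform constants.** For each unit vector $\lambda^0$, choose $s\in(\Phi(\lambda^0),k(\lambda^0))$ and apply Lemma 4.1. Since $z$ is bounded and $\Phi$ is continuous, the same steps work with a positive margin for all $\lambda$ near $\lambda^0$. Take a finite subcover of the sphere.

This yields $\eta\in(0,1]$, $M\ge\max\|\hat u\|$, and $\bar K\ge1$ with the following property. For each unit $\lambda$ there are $c$ and $K\le\bar K$ such that, at every full-support belief, some step satisfies $\|z\|\le M$ and
$$\lambda\cdot z\ge\Phi(\lambda)+5\eta-K\log\frac{1-q_c}{1-p_c}.\tag{4.4}$$
Define
$$T\equiv\Big\lceil\frac{\bar K\log(1/\underline\varepsilon)}{\eta}\Big\rceil,\qquad\nu\equiv\|I-\delta P\|,\qquad r\equiv\frac{\eta}{\|D\|}=\frac{(1-\delta)\eta}{\nu},\qquad R\equiv2(L+M+1).$$
Both $\nu T$ and $\overline\varepsilon$ are at most a constant times $\chi$. Choose $\bar\chi$ so that
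$$\nu TR^2\le\eta^2\quad\text{and}\quad2\bar K\overline\varepsilon\le\eta.\tag{4.5}$$
In particular, $\nu T\le1/4$ and $\overline\varepsilon\le1/2$. Since $\nu<1$, the matrix $\delta P$ is invertible.

**Step 2: Promises.** The state consists of a belief and a promise $v^t\in\mathbb R^{\mathcal C}$. In each period a step is played. If its realized charge is $z^t$, the next promise is defined by
$$v^t=(1-\delta)z^t+\delta Pv^{t+1}.\tag{4.6}$$
Equations (4.2) and (4.6) imply (2.3). It therefore suffices to choose steps that keep promises bounded at all histories.

Equation (4.6) can be rewritten as
$$v^{t+1}-v^t=(1-\delta)(Dv^{t+1}-z^t).\tag{4.7}$$
Applying $D$ gives $\|Dv^{t+1}-Dv^t\|\le\nu(\|Dv^{t+1}\|+M)$.

Suppose $v^0$ is within distance $r$ of $W$, so that $\|Dv^0\|\le L+1$. For $t\le T$, it follows that $\|Dv^t\|+M\le(1-\nu)^{-T}(L+M+1)\le R$. Hence, by (4.5),
$$\|Dv^t-Dv^0\|\le\nu TR\le\frac\eta2,\qquad\|v^t-v^0\|\le(1-\delta)TR\le\frac r2.\tag{4.8}$$

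**Step 3: Blocks.** Start from any promise in $W$ and play one neutral step. By (4.8), the new promise is within $r$ of $W$. From then on, every type has probability in $[\underline\varepsilon,1-\underline\varepsilon]$. Divide the remaining time into blocks of $T$ periods, and number periods from zero within each block. I show that a block which starts within $r$ of $W$ also ends there.

If $v^0$ is within $r/2$ of $W$, use neutral steps and apply (4.8). Otherwise, write $v^0=w+r'\lambda$, where $w$ is the projection of $v^0$ on $W$, $\lambda$ is a unit vector, and $r/2<r'\le r$. Throughout the block, use the steps in (4.4) for this $\lambda$.

The point $w$ maximizes $\lambda\cdot w'$ on $W$. Using $r\|D\|=\eta$ and (4.8), I obtain
$$\lambda\cdot Dv^t\le\Phi(\lambda)+2\eta\quad\text{for all }t\le T.\tag{4.9}$$
The type transition gives $1-p_c^{t+1}\ge(1-\overline\varepsilon)(1-q_c^t)$. When $K>0$, the logarithms in (4.4) therefore telescope:
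$$\sum_{t<T}\log\frac{1-q_c^t}{1-p_c^t}\le\log\frac{1-p_c^T}{1-p_c^0}+2T\overline\varepsilon\le\log(1/\underline\varepsilon)+2T\overline\varepsilon.$$
By the choice of $T$ and (4.5), every history satisfies
$$\sum_{t<T}\lambda\cdot z^t\ge T(\Phi(\lambda)+3\eta).$$
Together with (4.7) and (4.9), this gives $\lambda\cdot(v^T-v^0)\le-(1-\delta)T\eta$. Consequently,
$$\|v^T-w\|^2\le r^2-r(1-\delta)T\eta+(1-\delta)^2T^2R^2\le r^2.$$
The last inequality holds because $(1-\delta)TR^2=r\nu TR^2/\eta\le r\eta$. By (4.8), promises also remain bounded inside blocks. ∎

### 4.4 Completing the Proof

**Statement 1.** Choose finitely many points of $\operatorname{int}F$ such that every point of $F$ is within $\eta/2$ of one of them, and let $x$ be one of these points. The projection of the interior of a full-dimensional convex set is the interior of its projection. By Condition 1, there is thus $x'$ with $(x,x')$ in the interior of $(u,g)(\Gamma)$. Note that $|x_i'|\le1$.

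Let $z_{i\theta}\equiv x_i+\zeta\theta x_i'$. For $\zeta>0$, the map $(x,x')\mapsto z$ is a linear isomorphism, and it takes $(u,g)(\Gamma)$ to $U\equiv\{(u_c(\gamma))_c:\gamma\in\Gamma\}$. So $z\in\operatorname{int}U$. All points near $z$ therefore satisfy the constraints from the third line of the definition of $k$.

For the second line, every $\pi\in\Delta(\Theta_i)$ satisfies
$$\pi\cdot z_i\ge x_i-\zeta\quad\text{and}\quad m_i(u_{i\pi})\le m_i(u_i)+\zeta\|\hat g_i\|_\infty,$$
by (2.5). Since $x_i>m_i(u_i)$, it follows that $z\in\operatorname{int}V$ for all small $\zeta>0$.

By (4.1), $D^{-1}z$ is an equilibrium payoff when $\chi$ is small. Each of its coordinates for player $i$ is an average of $z_{i0}$ and $z_{i1}$, so it is within $\zeta$ of $x$. Taking $\bar\zeta\le\eta/2$ and minimizing the thresholds over the finitely many points proves the statement.

**Statement 2.** Given an on-path public history, actions are distributed according to $(\bar\sigma(h),\beta(h))\in\mathcal B$. The discounted distribution of outcomes is thus some $\gamma\in\Gamma$. Let $x\equiv u(\gamma)$. Player $i$'s ex ante payoff is within $\zeta$ of $x_i$, so by (3.1) both types' payoffs are within $2\zeta$ of $x_i$.

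Each type secures $\underline m_i(u_i)-\zeta$ by playing myopic best replies. Hence $x_i\ge m_i(u_i)-3\zeta$ for all $i$. The compact subsets of $u(\Gamma)$ defined by these inequalities decrease to $F$ as $\zeta\to0$, which proves the statement. ∎

## 5 Arbitrary Payoff Types

Now let $n=1$ and drop the index $i$. The types' payoff functions are arbitrary. A vector $z$ belongs to $V$ if and only if:

1. $\pi\cdot z\ge m(u_\pi)$ for every $\pi\in\Delta(\Theta)$; and
2. there are $\gamma_\theta\in\Gamma$ such that $z_\theta=u_\theta(\gamma_\theta)\ge u_\theta(\gamma_{\theta'})$ for all $\theta,\theta'$.

Sufficiency is immediate. For necessity, separation and the constraints with $\lambda_\theta>0$ give $\gamma\in\Gamma$ with $u_\theta(\gamma)\ge z_\theta$ and $u_{\theta'}(\gamma)\le z_{\theta'}$ for $\theta'\neq\theta$. The first condition and the minimax theorem give $\gamma^0\in\Gamma$ with $u_{\theta'}(\gamma^0)\le z_{\theta'}$ for every $\theta'$. A mixture of the two is the required $\gamma_\theta$.

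Thus $V$ is the payoff set of a static screening problem, of the kind in Shalev (1994). It contains no constraint from the need to randomize.

Let $Q$ be the generator of a continuous-time Markov chain on $\Theta$. Call a nonempty compact convex set $W$ *$Q$-stable* if, for every $\lambda\neq0$,
$$\lambda\cdot(I-Q)w\le k(\lambda)\quad\text{for some }w\in\arg\max_{w'\in W}\lambda\cdot w'.\tag{5.1}$$

**Theorem 3.** *Suppose $V$ has nonempty interior and $m(u_\pi)=\underline m(u_\pi)$ for all $\pi$. The latter holds under perfect monitoring. Let $(\delta_\ell,P_\ell)$ satisfy*
$$\delta_\ell\to1,\qquad\frac{P_\ell-I}{1-\delta_\ell}\to Q,\qquad(1-\delta_\ell)\log(1/\underline\varepsilon_\ell)\to0.$$
*Then there is a largest $Q$-stable set $W(Q)$. For any priors $p_\ell$, the sets $E(\delta_\ell,P_\ell,p_\ell)$ converge to $W(Q)$ in the Hausdorff distance.*

The proof is in Appendix A. The hypotheses on the sequence hold when an irreducible chain with generator $Q$ is sampled at intervals of length $\Delta\to0$ and $\delta=e^{-\Delta}$.

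They also allow $Q=0$. In that case (5.1) says that $W\subset V$, so $W(0)=V$. Types are then unlikely to change within the relevant horizon, and yet the constraint that Pei (2020, 2021) finds for permanent types is absent.

The highest payoff has a simple formula that requires no restriction on the ratio of $\overline\varepsilon$ to $1-\delta$. Let $u_\theta^*\equiv\max_{\gamma\in\Gamma}u_\theta(\gamma)$ be type $\theta$'s mixed Stackelberg payoff. Then $D^{-1}u^*$ is the payoff from committing, in every period, to the Stackelberg action of one's current type.

**Corollary 2.** *Suppose $V$ has nonempty interior. For every $\eta>0$, there is $\bar\chi>0$ such that the following holds when $\chi\le\bar\chi$, for every prior. No equilibrium gives any type $\theta$ more than $(D^{-1}u^*)_\theta+\eta$, and some equilibrium gives every type $\theta$ at least $(D^{-1}u^*)_\theta-\eta$.*

The proof is in Appendix B.

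## 6 Conclusion

The bounds that myopic opponents place on patient players' payoffs can be removed by arbitrarily small private shocks, provided that the shocks are persistent but not too close to permanent. With one long-run player, the same construction gives the exact limit set for arbitrary payoff types.

The analysis assumes private values and separately identified actions. With several long-run players and large differences between types, Proposition 1 gives only an inner bound. Under noisy monitoring, I also leave open the lower boundary of the payoff set when threat and minmax payoffs differ.

## Appendix A: Proof of Theorem 3

Along the sequence, $\chi_\ell\to0$ and $D_\ell\to D_\infty\equiv I-Q$, which is invertible. Write $\psi_W(\lambda)\equiv\max_{w\in W}\lambda\cdot w$ for the support function of $W$.

### A.1 Every Stable Set Is Attained

Let $W$ be $Q$-stable. I show that sets arbitrarily close to $W$ lie in $E(\delta_\ell,P_\ell,p_\ell)$ for all large $\ell$. Condition (5.1) concerns one maximizer, while Proposition 1 requires a bound at all of them. Averaging closes this gap.

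For $\tau\in(0,1)$, let $W_\tau$ be the compact convex set with support function
$$\psi_\tau(\lambda)\equiv\frac1\tau\int_0^\tau\psi_W(e^{-sD_\infty^\top}\lambda)\,ds.$$
Then $W_\tau\to W$ as $\tau\to0$.

Let $w$ maximize $\lambda\cdot w'$ on $W_\tau$. The function
$$s\mapsto\psi_\tau(e^{-sD_\infty^\top}\lambda)-\lambda\cdot e^{-sD_\infty}w$$
is differentiable on $\mathbb R$, nonnegative, and zero at $s=0$. Its derivative vanishes there, which gives
$$\lambda\cdot D_\infty w=\Phi_\tau(\lambda)\equiv\frac{\psi_W(\lambda)-\psi_W(e^{-\tau D_\infty^\top}\lambda)}{\tau}.$$
The function $\Phi_\tau$ is continuous. If $w^0$ is the maximizer supplied by (5.1), then $\psi_W(e^{-\tau D_\infty^\top}\lambda)\ge\lambda\cdot e^{-\tau D_\infty}w^0$. Expanding the exponential shows that $\Phi_\tau\le k+C\tau$ on the unit sphere, where $C$ depends only on $W$ and $Q$.

Choose $z^0$ and $\eta_0>0$ such that the ball of radius $\eta_0$ around $z^0$ lies in $V$. Then $\lambda\cdot z^0\le k(\lambda)-\eta_0$ for unit $\lambda$. Given $\omega\in(0,1)$, choose $\tau$ with $C\tau\le\omega\eta_0/3$, and set
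$$W'\equiv(1-\omega)W_\tau+\omega D_\infty^{-1}z^0,\qquad\Phi(\lambda)\equiv(1-\omega)\Phi_\tau(\lambda)+\omega\lambda\cdot z^0+\frac{\omega\eta_0}{3}.$$
Then $\Phi<k$. Every maximizer of $\lambda\cdot w$ on $W'$ satisfies $\lambda\cdot D_\infty w=\Phi(\lambda)-\omega\eta_0/3$. Since $D_\ell\to D_\infty$, Proposition 1 applies to $W'$ for all large $\ell$. Finally, $W'\to W$ as $\omega$ and $\tau$ tend to zero.

### A.2 Equilibrium Payoffs Lie in a Stable Set

Consider all limit points of sequences $v_\ell\in\bigcup_pE(\delta_\ell,P_\ell,p)$, and let $W^*$ be their convex hull. It is compact. It is nonempty by Section A.1, because $\{D_\infty^{-1}z^0\}$ is stable. Continuation values are equilibrium payoffs for some prior, so their distance from $W^*$ tends to zero uniformly.

I show that $W^*$ is stable. Fix $\lambda$ with $k(\lambda)<\infty$, and fix $\tau\in(0,1)$. Along a subsequence, choose equilibria with $\lambda\cdot v(h^0)\to\psi_{W^*}(\lambda)$. I suppress the index $\ell$.

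Define a strategy $x(h)$ as follows.

- If $\lambda\le0$, let $x(h)$ minimize $u_\lambda(\cdot,\beta(h))$.
- Otherwise $\lambda$ has exactly one positive coordinate $\theta$. Let $x(h)=\sigma_\theta(h)$, as if the type were always $\theta$.

Expectations below refer to the play induced by $x$ and $\beta$. Write $\bar v^t\equiv\mathbb E\,v(h^t)$ and $f_t\equiv\mathbb E\,u_\lambda(x(h^t),\beta(h^t))$.

In (2.3), every type's value is at least his payoff from $x(h)$, with equality for the type whose weight is positive. Hence
$$\lambda\cdot(\bar v^t-\bar v^{t+1})\le(1-\delta)(f_t-\lambda\cdot D\bar v^{t+1}).$$
Let $\tilde\delta\equiv1-(1-\delta)/\tau$, which is in $(0,1)$ for large $\ell$. Multiplying by $\tilde\delta^t$ and summing gives
$$\lambda\cdot v(h^0)-\lambda\cdot w\le\tau(\bar f-\lambda\cdot Dw),\tag{A.1}$$
where $w\equiv(1-\tilde\delta)\sum_t\tilde\delta^t\bar v^{t+1}$ and $\bar f\equiv(1-\tilde\delta)\sum_t\tilde\delta^tf_t$.

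I claim that $\limsup\bar f\le k(\lambda)$. If $\lambda\le0$, then $f_t\le k(\lambda)$ for every $t$, because $m=\underline m$.

Otherwise, for $t\ge1$, define
$$H_t\equiv\mathbb E[-\log p_\theta(h^t)]\in[0,\log(1/\underline\varepsilon)],\qquad d_t\equiv\mathbb E\|\sigma_\theta(h^t)-\bar\sigma(h^t)\|_1^2.$$
By Bayes' rule and (2.1),
$$\mathbb E\Big[\log\frac{q_\theta}{p_\theta}\,\Big|\,h^t\Big]=\mathrm{KL}\big(\rho(\cdot|\sigma_\theta)\,\|\,\rho(\cdot|\bar\sigma)\big)\ge\kappa\|\sigma_\theta-\bar\sigma\|_1^2.\tag{A.2}$$
Also $p_\theta(h^{t+1})\ge(1-\overline\varepsilon)q_\theta$. Therefore $\kappa d_t\le H_t-H_{t+1}+2\overline\varepsilon$, and
$$\kappa(1-\tilde\delta)\sum_{t\ge1}\tilde\delta^td_t\le(1-\tilde\delta)\log(1/\underline\varepsilon)+2\overline\varepsilon\to0.$$
Since $u_\lambda(\bar\sigma(h),\beta(h))\le k(\lambda)$ at every history, and period $0$ has vanishing weight, the claim follows from the Cauchy–Schwarz inequality.

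Passing to a further subsequence in (A.1) yields $w_\tau\in W^*$ with
$$0\le\psi_{W^*}(\lambda)-\lambda\cdot w_\tau\le\tau\big(k(\lambda)-\lambda\cdot D_\infty w_\tau\big).$$
As $\tau\to0$, any limit point of $w_\tau$ maximizes $\lambda\cdot w$ on $W^*$ and satisfies (5.1). So $W^*$ is stable.

By Section A.1, every stable set is contained in $W^*$, so $W^*=W(Q)$. Applying Section A.1 to $W^*$ shows that all its points are approximated, uniformly, by equilibrium payoffs for the priors $p_\ell$. The reverse approximation holds by the definition of $W^*$. ∎

## Appendix B: Proof of Corollary 2

**Attainability.** I first check that $u^*\in V$. Take any $z\in V$. The constraints for the coordinate directions give $z\le u^*$. Hence $\lambda\cdot u^*\le\lambda\cdot z\le k(\lambda)$ when $\lambda\le0$. If $\lambda_\theta$ is the only positive coordinate, let $\gamma$ maximize $u_\theta$ on $\Gamma$. Then $\lambda\cdot u^*\le u_\lambda(\gamma)\le k(\lambda)$.

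Since $V$ is convex with nonempty interior, there are interior points arbitrarily close to $u^*$. Apply (4.1) to one of them, and recall that $D^{-1}$ is stochastic.

**Upper bound.** Consider equilibrium play starting from type $\theta$, and let $\theta_t$ be the realized type. For $t\ge1$, set
$$H_t\equiv\mathbb E[-\log p_{\theta_t}(h^t)],\qquad d_t\equiv\mathbb E\|\sigma_{\theta_t}(h^t)-\bar\sigma(h^t)\|_1^2.$$
We have $p_{\theta_{t+1}}(h^{t+1})\ge q_{\theta_t}P(\theta_t,\theta_{t+1})$, and
$$\mathbb E[-\log P(\theta_t,\theta_{t+1})]\le\overline\varepsilon\big(1+\log(1/\underline\varepsilon)\big).$$
Applying (A.2) conditional on $(h^t,\theta_t)$ gives
$$\kappa d_t\le H_t-H_{t+1}+\overline\varepsilon\big(1+\log(1/\underline\varepsilon)\big).$$
It follows that $\kappa(1-\delta)\sum_{t\ge1}\delta^td_t\le3\chi$.

At every history, $u_{\theta_t}(\bar\sigma,\beta)\le u^*_{\theta_t}$. By the Cauchy–Schwarz inequality, type $\theta$'s payoff is at most
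$$(D^{-1}u^*)_\theta+C\big(1-\delta+\sqrt\chi\big),$$
where $C$ depends only on stage payoffs and $\kappa$. This proves the bound, since $1-\delta\le\chi/\log2$. ∎
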